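# Every quantum cellular automaton is equivalent to a translation invariant one

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quantum cellular automaton (QCA) is an automorphism of the local operator algebra of a spin system that enlarges supports by a bounded distance. Let $\mathfrak Q(d)$ be the group of all QCA on $\mathbb Z^d$ modulo finite depth circuits and locally finite ancillas. We prove, in every dimension, that each class in $\mathfrak Q(d)$ contains a translation invariant nearest neighbor QCA. The class of a QCA is determined by its action on any one cube whose side is proportional to the range. Consequently there are only countably many classes up to deformation. We also show that periodic QCA modulo periodic circuits form the group
$$\mathfrak Q(d)\oplus\bigoplus_{0<j<d}\big(\mathfrak Q(j)\otimes\mathbb Q\big)^{\oplus\binom dj},$$
and that every state which is invertible by a circuit is in the phase of a periodic state. The proof carries the Laurent extension theorem, which underlies the classification of Clifford QCA, over to arbitrary QCA.

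## 1. Introduction

A topological phase should not depend on how the microscopic degrees of freedom are arranged in space. Models, however, are nearly always built from a repeating unit cell, and the algebraic tools that classify them start from this repetition. Two things could go wrong. There could be phases that only aperiodic systems realize. Also, two periodic systems could be connected through aperiodic ones without being connected through periodic ones. We settle both questions for strictly local unitary dynamics, that is, for quantum cellular automata (QCA).

Modulo finite depth circuits, QCA in one dimension are classified by a rational index [6], and in two dimensions there are only shifts [5]. In three dimensions there are further classes. Candidates were constructed in [9], and their nontriviality against arbitrary circuits was recently proved [15, 21]. The full classification is unknown for $d\ge3$.

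The general theory has developed along two lines. The first assumes translation invariance. Haah [7] classified translation invariant Clifford QCA over prime qudits in all dimensions by the Laurent extension theorems of Novikov and Ranicki [17, 19]. Each lattice direction splits the group into a boundary part and a part made of decoupled layers, and coarse graining removes the layers because they have finite order. The second line assumes no symmetry and no Clifford structure. It relates QCA to invertible subalgebras [8], and organizes them into a spectrum [12] and a coarse homology theory [16]. See [13] for infinite dimensional sites.

The two lines are known to meet when the problem is linear. This holds for algebraic $K$- and $L$-theory [2, 18, 19], and for Clifford QCA by work of Yang [20]. For general QCA the closest results that we know are these.

- Hastings [10] raised the problems of comparing periodic with aperiodic classifications, and homotopy invariants with locally computable ones. His torus trick makes a periodic system that reproduces a finite patch of a given one. Agreement on a patch does not by itself give an equivalence.
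- Haah [8] constructs from a boundary algebra a QCA that is translation invariant along one axis.
- Freedman, Haah and Hastings [4] show that translation invariant QCA form coherent families on tori, if $d=3$ or if the QCA is Clifford.

A word on ancillas is needed. In the group $\mathfrak Q(d)$ every site is finite dimensional, but the dimensions need not be uniformly bounded. In the group $\mathfrak Q_{\rm per}(d)$ the QCA, the ancillas and the gates are all periodic, and the period may be enlarged, as in [7]. There all dimensions are bounded. Replacing circuits by continuous deformations of bounded range gives quotient groups $\mathfrak Q^h(d)$ and $\mathfrak Q^h_{\rm per}(d)$. Precise definitions are in §2. Our first result says that aperiodicity creates no new class.

**Theorem 1.1.** *Let $d,r\ge1$ and $R=3\cdot6^d\,r$.*

*(a) Every class of $\mathfrak Q(d)$ contains a QCA of range $1$ that commutes with all translations.*

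*(b) Two QCA of range $r$ that agree on one cube of radius $R$ have the same class in $\mathfrak Q(d)$.*

*(c) The group $\mathfrak Q^h(d)$ is countable. For each $n$, the QCA of range $r$ whose site dimensions are at most $n$ on some cube of radius $R$ represent only finitely many classes of $\mathfrak Q^h(d)$.*

By (b), every invariant of $\mathfrak Q(d)$ is locally computable, just as the one-dimensional index is.

The second result determines what periodicity adds. Let $\alpha$ be periodic and let $J\subsetneq\{1,\dots,d\}$. Close up each axis $i\notin J$ into a circle of length $L_i$. This gives a QCA in $|J|$ dimensions. Its class, divided by $\prod_{i\notin J}L_i$, is the **weak invariant** $w_J(\alpha)\in\mathfrak Q(|J|)\otimes\mathbb Q$. We will show that it is independent of the lengths when they are chosen, one after another, sufficiently divisible.

**Theorem 1.2.** *The class in $\mathfrak Q(d)$ and the weak invariants give an isomorphism*
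$$\mathfrak Q_{\rm per}(d)\ \cong\ \mathfrak Q(d)\ \oplus\bigoplus_{\emptyset\ne J\subsetneq\{1,\dots,d\}}\mathfrak Q(|J|)\otimes\mathbb Q .$$
*The same holds with $\mathfrak Q^h$ in place of $\mathfrak Q$ throughout.*

| $d$ | $1$ | $2$ | $3$ | $4$ |
|---|---|---|---|---|
| $\mathfrak Q_{\rm per}(d)$ | $\mathbb Q_{>0}$ | $\Phi^2$ | $\mathfrak Q(3)\oplus\Phi^3$ | $\mathfrak Q(4)\oplus(\mathfrak Q(3)\otimes\mathbb Q)^4\oplus\Phi^4$ |

*Table 1. Periodic QCA in low dimensions. Here $\Phi=\mathbb Q_{>0}\otimes_{\mathbb Z}\mathbb Q$ is the group of flows per unit cross section along one axis. These flows are realized by shifts.*

In particular, modulo shifts, the periodic and the aperiodic classifications coincide in three dimensions. The two theorems also give a result on states. Call a pure state **invertible** if its tensor product with some other state is prepared from a pure product state by a circuit.

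**Theorem 1.3.** *Every invertible state on $\mathbb Z^d$ is related to a periodic invertible state by a circuit, after both are tensored with pure product states.*

We take the plan of the proof from [7]. We treat one axis at a time, establish a split exact sequence, and iterate. The modules and forms of [7] are not available, so the maps are built geometrically. A thick slab of $\alpha$ is joined at both ends to a slab of $\alpha^{-1}$, and the resulting circle is unrolled to a line. This is modeled on the wrapping up construction of geometric topology [11]. It respects any periodicity already obtained along other axes, which is what allows iteration.

The paper is organized as follows.

In §2 we define groups of QCA that are periodic along a prescribed set of axes. These interpolate between $\mathfrak Q(d)$ and $\mathfrak Q_{\rm per}(d)$.

In §3 we glue QCA from local rules and show that a class can be read off a slab.

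In §4 we prove the split exact sequence.

In §5 we iterate it to prove 1.1 and 1.2, and draw consequences for coarse graining and for aperiodic circuits.

In §6 we prove 1.3.

**Conventions.** For a finite set $I$ of axes, $\mathbb Z^I$ has the maximum metric, and $B_r(s)$ is the ball of radius $r$ about $s$. When an axis $z$ is singled out we put $Y=\mathbb Z^{I\setminus z}$ and call the $z$-coordinate the **height**. The slab $[a,b]$ means $Y\times[a,b]$.

A **spin system** $q$ assigns a dimension $q(s)\ge1$ to each site. The algebraic tensor product of the matrix algebras on a set $S$ of sites is $\mathcal A(S)$. Tensor products of spin systems are taken site by site. A **QCA of range** $r$ is a $*$-automorphism $\alpha$ of the full algebra with $\alpha(\mathcal A(s))\subseteq\mathcal A(B_r(s))$ for all $s$.

The commutant of a collection of tensor factors is generated by the remaining factors. Hence $\alpha^{-1}$ also has range $r$, and a QCA that fixes some tensor factors pointwise restricts to the remaining ones.

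Two QCA of range $r$ **agree on** $S$ if their spin systems coincide within distance $r$ of $S$ and they are equal on $\mathcal A(S)$. Their inverses are then equal at every site $s$ with $B_r(s)\subseteq S$.

## 2. Circuits and equivalence classes

A **layer** is conjugation by a product of unitaries, called gates, whose supports are disjoint and of uniformly bounded diameter. A **circuit** is a finite composition of layers. Its **light cone** is the sum, over the layers, of the largest gate diameter.

Suppose a circuit has light cone at most $\rho$, and delete all gates not contained in a set $B$. The result is the identity outside $B$, and equals the original circuit at each site $s$ with $B_\rho(s)\subseteq B$.

A **deformation** is a family $\alpha_t$, $0\le t\le1$, of QCA on one spin system with a common range, such that $t\mapsto\alpha_t(x)$ is continuous for every local operator $x$.

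Let $P\subseteq I$. A spin system, QCA, family of gates or deformation is **$P$-periodic** if it is invariant under $b\mathbb Z^P$ for some $b\ge1$. It is **periodic** if this holds with $P=I$.

**Remark 2.1.** Let $u_s$ be commuting unitaries indexed by sites, with $u_s$ supported within a fixed distance of $s$. Conjugation by $\prod_su_s$ is a circuit, as we see by sorting the sites by their residue modulo a large integer. If the family is $P$-periodic, we take that integer to be a multiple of the period, and the circuit is $P$-periodic.

Let $\alpha$ have range $r$. On two copies of its spin system, let $S_s$ be the unitary that swaps the copies at site $s$. For a set $\Omega$ of sites, let $\sigma_\Omega$ be conjugation by $\prod_{s\in\Omega}S_s$, and put
$$D_\Omega(\alpha)=(\alpha\otimes\mathrm{id})\,\sigma_\Omega\,(\alpha^{-1}\otimes\mathrm{id})\,\sigma_\Omega .$$

**Lemma 2.2.** *The QCA $D_\Omega=D_\Omega(\alpha)$ has range $2r$. It is a circuit with gates $S_s$ and $(\alpha\otimes\mathrm{id})(S_s)$ for $s\in\Omega$. It equals $\alpha\otimes\alpha^{-1}$ at every site $s$ with $B_r(s)\subseteq\Omega$. Moreover,*
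$$D_\Omega^{-1}=\sigma_\Omega D_\Omega\sigma_\Omega. \tag{1}$$

For $\Omega=\mathbb Z^I$ this is the observation of [1] that $\alpha\otimes\alpha^{-1}$ is a circuit. Truncations of this circuit are used in [4].

*Proof.* The first three factors of $D_\Omega$ make up conjugation by the commuting unitaries $(\alpha\otimes\mathrm{id})(S_s)$, so 2.1 applies. If $B_r(s)\subseteq\Omega$, then on an operator at $s$ both factors $\sigma_\Omega$ act as the full swap, and the composition is $\alpha\otimes\alpha^{-1}$. Finally, $D_\Omega$ is a product of two involutions, the second being $\sigma_\Omega$. This gives (1). ∎

A $P$-periodic QCA $\alpha$ is **trivial** if $\alpha\otimes\mathrm{id}$ is a $P$-periodic circuit for some $P$-periodic ancilla system. It is **homotopically trivial** if some such $\alpha\otimes\mathrm{id}$ is joined to the identity by a $P$-periodic deformation. Two QCA $\alpha,\beta$ are **equivalent** if $\alpha\otimes\beta^{-1}$ is trivial. Let $\mathfrak Q(I,P)$ be the set of classes, and let $\mathfrak Q^h(I,P)$ be its homotopy version. For $|I|=d$ we set
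$$\mathfrak Q(d)=\mathfrak Q(I,\emptyset),\qquad \mathfrak Q_{\rm per}(d)=\mathfrak Q(I,I).$$
Every automorphism of a matrix algebra is inner, so $\mathfrak Q(0)=0$.

**Proposition 2.3.** *$\mathfrak Q(I,P)$ is an abelian group under $\otimes$, and $\mathfrak Q^h(I,P)$ is a quotient of it. For QCA on the same spin system, $[\alpha\beta]=[\alpha]+[\beta]$.*

This is standard [4].

*Proof.* Conjugating a layer by a QCA gives commuting gates of bounded diameter, so circuits form a normal subgroup by 2.1. Endpoints of deformations of the identity also form a normal subgroup. It contains the circuits, since each gate can be contracted to $1$.

Equivalence is reflexive by 2.2, and it is clearly symmetric. If $\alpha\otimes\beta^{-1}$ and $\beta\otimes\gamma^{-1}$ are trivial, we tensor them and cancel the circuit $\beta^{-1}\otimes\beta$. This shows that $\alpha\otimes\gamma^{-1}$ is trivial. Thus the classes form an abelian group with $-[\alpha]=[\alpha^{-1}]$.

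Composing with a circuit does not change a class, and $\alpha\beta\otimes\mathrm{id}=(\alpha\otimes\beta)(\beta\otimes\beta^{-1})$. This proves the last claim. ∎

Let $f:\mathbb Z^I\to\mathbb Z^I$ be a Lipschitz map with finite fibers. Moving the matrix algebra at each site $s$ to the site $f(s)$ turns a QCA $\alpha$ into a QCA $f_*\alpha$.

**Lemma 2.4.** *If $|f(s)-s|$ is bounded and $f$ commutes with $b\mathbb Z^P$ for some $b\geq 1$, then $[f_*\alpha]=[\alpha]$ in $\mathfrak Q(I,P)$.*

*Proof.* On the tensor product of the two spin systems, swap each matrix algebra with its moved copy. This is a $P$-periodic circuit by 2.1. It conjugates $\alpha\otimes\mathrm{id}$ to $\mathrm{id}\otimes f_*\alpha$. ∎

## 3. Gluing and blending

Fix an axis $z$. Being a QCA is a local condition, in the following sense.

**Lemma 3.1.** *Consider a spin system on $Y\times\mathbb Z$, or on $Y\times\mathbb Z/L$ with $L>6r$, and unital $*$-homomorphisms $a_s:\mathcal A(s)\to\mathcal A(B_r(s))$. Suppose that for each height $h$ there is a QCA of range $r$, on a lattice of either kind, with two properties:*

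*(i) its spin system on some $6r+1$ consecutive heights is identified with the given one on $[h-3r,h+3r]$;*

*(ii) under this identification it equals $a_s$ for all $s$ in $[h-2r,h+2r]$.*

*Then the maps $a_s$ extend to a QCA of range $r$.*

*Proof.* Let $s\ne s'$. If their heights differ by more than $2r$, the images of $a_s$ and $a_{s'}$ have disjoint supports. Otherwise the images commute by (ii). So the $a_s$ extend to a unital $*$-homomorphism $a$, which is injective because the algebra is simple.

Let $x\in\mathcal A(s)$ with $s$ at height $h$, and let $\alpha$ be the QCA given for $h$. Then $y=\alpha^{-1}(x)$ is supported in $[h-r,h+r]$, and $a(y)=\alpha(y)=x$. So $a$ is surjective. ∎

We use this in three ways.

- **Splicing.** If $\alpha$ and $\beta$ have range $r$ and agree on $[h-2r,h+2r]$, there is a QCA that agrees with $\alpha$ at heights $\le h+2r$ and with $\beta$ at heights $\ge h-2r$.
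- **Unrolling.** A QCA of range $r$ on $Y\times\mathbb Z/L$ with $L>6r$ lifts to a QCA on $Y\times\mathbb Z$ of period $L$.
- **Compactifying.** If $\alpha$ has range $r$ and period $L>6r$ along $z$, it descends to $Y\times\mathbb Z/L$. Merging each circle into one site gives a QCA $c_L\alpha$ on $Y$.

Unrolling and compactifying respect tensor products. They respect a composition if $L$ exceeds six times the sum of the ranges, as one checks on single sites. In particular, let $z\in P$ and let $\alpha$ be trivial in $\mathfrak Q(I,P)$. Then $c_L\alpha$ is trivial in $\mathfrak Q(I\setminus z,P\setminus z)$ for all sufficiently divisible $L$. The same holds for $\mathfrak Q^h$.

**Lemma 3.2.** *Let $z\notin P$. A $P$-periodic QCA that is the identity at all sufficiently low heights, or at all sufficiently large heights, is trivial in $\mathfrak Q(I,P)$.*

This is Eilenberg's swindle; compare [12, 16]. It is the only place where ancillas of unbounded dimension are introduced.

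*Proof.* Say $\gamma$ is the identity below height $0$. Discarding the fixed sites, we may assume that $q=1$ there. Let $T$ be the upward unit translation. Then $\Sigma=\bigotimes_{k\ge0}T^k_*\gamma$ is a QCA, because only finitely many factors are present at each site. We have $\Sigma=\gamma\otimes T_*\Sigma$, and $[T_*\Sigma]=[\Sigma]$ by 2.4. Hence $[\gamma]=0$. ∎

**Proposition 3.3.** *Let $z\notin P$. If $P$-periodic QCA $\alpha,\beta$ of range $r$ agree on a slab $[h-2r,h+2r]$, then $[\alpha]=[\beta]$ in $\mathfrak Q(I,P)$.*

*Proof.* Let $\gamma$ be the splice. By symmetry it suffices to show that $[\alpha]=[\gamma]$.

Let $\Omega$ be the set of sites of height $\le h$. The gates of $D_\Omega(\alpha)$ lie at heights $\le h+r$, where $\alpha$ and $\gamma$ have the same spin system. So we may let this circuit act on the system of $\alpha\otimes\gamma^{-1}$. At heights $\le h-r$ it equals $\alpha\otimes\alpha^{-1}$, which there equals $\alpha\otimes\gamma^{-1}$. Therefore $D_\Omega(\alpha)^{-1}(\alpha\otimes\gamma^{-1})$ is trivial by 3.2. ∎

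**Lemma 3.4.** *Let $z\notin P$, and let $f$ replace the height $h$ by $\lfloor h/b\rfloor$. Then $[f_*\alpha]=[\alpha]$ in $\mathfrak Q(I,P)$.*

*Proof.* Let $g$ equal the identity at negative heights and $f$ at nonnegative heights. Then $g_*\alpha$ agrees with $\alpha$ far below and with $f_*\alpha$ far above. Apply 3.3 twice. ∎

## 4. Descent and ascent

In this section $z\in P$, $I'=I\setminus z$ and $P'=P\setminus z$. Forgetting the periodicity along $z$ gives a homomorphism
$$F:\mathfrak Q(I,P)\to\mathfrak Q(I,P').$$
Its target plays the role that the Witt group of boundary forms plays in [7].

### 4.1. Going up by wrapping

Let $\alpha$ be a $P'$-periodic QCA of range $r$. Put
$$\Omega=[-17r,17r],\qquad N=18r,\qquad L_0=4N+2=72r+2 .$$
The gates of $D=D_\Omega(\alpha)$ lie in $[-N,N]$, so we may restrict $D$ to two copies, or sheets, of this slab.

Arrange the sheets on $Y\times\mathbb Z/L_0$ as follows. Height $h$ of the first sheet goes to position $h$, and height $h$ of the second sheet goes to position $2N+1-h$. Thus we travel up the first sheet and return down the second.

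On this lattice $D$ has range $6r$. Indeed, at heights $|h|\le16r$ it equals $\alpha\otimes\alpha^{-1}$, which has range $r$ and does not mix the sheets. A site of height $h>16r$, on either sheet, has position in $[N-2r+1,N+2r]$. Its image is supported at heights $>14r$, hence at positions in $[N-4r+1,N+4r]$. The other end is symmetric, and the range along $Y$ is $2r$.

Since $L_0>36r$, we can unroll $D$. The result is the **wrap** $W\alpha$. It depends on the chosen bound $r$, which we suppress.

**Proposition 4.1.** *The wrap has the following properties.*

*(a) $W\alpha$ is $P$-periodic of range $6r$, and $F[W\alpha]=[\alpha]$.*

*(b) $2[c_LW\alpha]=0$ in $\mathfrak Q(I',P')$ for every multiple $L$ of $L_0$.*

*(c) $W(\mathrm{id})=\mathrm{id}$ and $W(\alpha\otimes\mathrm{id})=W\alpha\otimes\mathrm{id}$. Wrapping takes a $P'$-periodic deformation of range $r$ to a $P$-periodic deformation.*

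*(d) The action of $W\alpha$ on the sites above $y\in Y$ is determined by the action of $\alpha$ on $B_r(y)\times[-17r,17r]$ and the spin system within distance $r$ of that set.*

*Proof.* (a) The spin systems of $\alpha$ and $W\alpha$ coincide on $[-18r,18r]$, and the two QCA are equal on $[-12r,12r]$. Apply 3.3 with range $6r$.

(b) Let $\varrho$ be the full swap of the two sheets. On the circle it is the reflection $p\mapsto2N+1-p$. Let $\varepsilon$ be the swap of the sheets at heights $17r<|h|\le N$. On the circle it has range $2r$. Since $\sigma_\Omega=\varrho\varepsilon=\varepsilon\varrho$, equation (1) reads
$$D^{-1}=\varrho\,(\varepsilon D\varepsilon)\,\varrho .$$
The ranges in $\varepsilon D\varepsilon$ add up to $10r$, and $L_0>60r$. So this identity lifts to $Y\times\mathbb Z$, with $\varrho$ lifted to the reflection given by the same formula. It then descends to $Y\times\mathbb Z/L$. There the reflection and $\varepsilon$ only permute sites within each circle. After the circles are merged they are layers of single-site gates. Hence $c_LW\alpha$ is conjugate to its own inverse by a circuit, which proves (b).

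(c) and (d). These follow from the list of gates in 2.2. The gate $(\alpha\otimes\mathrm{id})(S_s)$ depends only on $\alpha|_{\mathcal A(s)}$, and it does so continuously. It can act nontrivially on a site only if that site is within distance $r$ of $s$. ∎

### 4.2. Going up by stacking

For a $P'$-periodic QCA $\gamma$ on $Y$, let the **stack** $\mathrm{St}_b\gamma$ consist of one copy of $\gamma$ at each height divisible by $b$. Stacking respects tensor products and both kinds of triviality. Moving $k$ consecutive copies to one height gives, by 2.4,
$$[\mathrm{St}_b\gamma]=[\mathrm{St}_{kb}\,\gamma^{\otimes k}].$$
For an abelian group $A$, the group $A\otimes\mathbb Q$ is the direct limit of copies of $A$ under multiplication by positive integers. We therefore obtain a homomorphism
$$\mathrm{St}:\mathfrak Q(I',P')\otimes\mathbb Q\to\mathfrak Q(I,P),\qquad[\gamma]\otimes\tfrac1b\mapsto[\mathrm{St}_b\gamma],$$
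and likewise for $\mathfrak Q^h$. In particular, a stack of a class of finite order is trivial. This is the mechanism by which coarse graining removes the lower dimensional invariants in [7].

A stack is the tensor product of its parts at negative and at nonnegative heights. So $F\circ\mathrm{St}=0$ by 3.2.

### 4.3. The kernel of the forgetful map

**Proposition 4.2.** *If $\alpha$ is $P$-periodic and trivial in $\mathfrak Q(I,P')$, then $[\alpha]\in\mathfrak Q(I,P)$ lies in the image of $\mathrm{St}$.*

*Proof.* Write $\alpha\otimes\mathrm{id}=C$, where the ancillas and the circuit $C$ are $P'$-periodic. Let $r$ bound the light cone of $C$, and hence the range of $\alpha$. Delete the gates of $C$ that meet negative heights. The remaining circuit is the identity at heights $<0$ and equals $\alpha\otimes\mathrm{id}$ at heights $\ge r$. In particular it fixes all ancillas outside $[0,r)$, and we discard those.

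Let $b\ge5r$ be a period of $\alpha$ along $z$. Repeat the remaining ancillas with period $b$, and let $\tilde\alpha$ be $\alpha\otimes\mathrm{id}$ on this $P$-periodic system. Extend the truncated circuit by the identity on the new ancillas. We obtain a QCA $\theta_0$ of range $r$ that is the identity at heights $<0$ and equals $\tilde\alpha$ at heights $\ge r$. Let $\theta_1$ be its translate by $b$, and put
$$\gamma=\theta_1^{-1}\theta_0 .$$

At heights $<0$, both $\theta_0$ and $\theta_1$ are the identity. At heights $\ge b+r$, both equal $\tilde\alpha$. So $\gamma$ is the identity outside $[0,b+r)$. If $x$ is supported in $[r,b-r)$, then $\theta_0(x)=\tilde\alpha(x)$ is supported below height $b$ and is fixed by $\theta_1$. So $\gamma=\tilde\alpha$ on $[r,b-r)$.

Let $\Gamma$ be the product of the translates of $\gamma$ by all multiples of $2b$. These act on disjoint slabs. Then $\Gamma'=\Gamma^{-1}\tilde\alpha$ has range $3r$, and it is the identity on the slabs $[r,b-r)+2b\mathbb Z$. Each of these has thickness at least $3r$, so $\Gamma'$ preserves the algebra of each slab lying between two consecutive ones.

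Thus $\Gamma$ and $\Gamma'$ are both $P$-periodic products of QCA on disjoint slabs. By 2.4, collapsing each slab to a single height shows that they are equivalent to stacks. Finally, $[\alpha]=[\Gamma]+[\Gamma']$. ∎

### 4.4. Going down by compactifying

**Theorem 4.3.** *For $P$-periodic $\alpha$, the element*
$$w(\alpha)=[c_L\alpha]\otimes\tfrac1L\ \in\ \mathfrak Q(I',P')\otimes\mathbb Q$$
*is the same for all sufficiently divisible $L$. It depends only on $[\alpha]$, and it vanishes on wraps. The sequence*
$$0\to\mathfrak Q(I',P')\otimes\mathbb Q\xrightarrow{\ \mathrm{St}\ }\mathfrak Q(I,P)\xrightarrow{\ F\ }\mathfrak Q(I,P')\to0$$
*is exact and is split by $w$. Hence $(F,w)$ is an isomorphism onto the direct sum of the outer terms. The same holds for $\mathfrak Q^h$.*

This is the counterpart, for arbitrary QCA, of the split exact sequences of [7, §§5–6].

*Proof.* By 4.1(a), the $P$-periodic QCA $\alpha\otimes(W\alpha)^{-1}$ is trivial in $\mathfrak Q(I,P')$. By 4.2 there are $\gamma$ and $b$ with
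$$[\alpha]=[W\alpha]+[\mathrm{St}_b\gamma]\quad\text{in }\mathfrak Q(I,P). \tag{2}$$
For all sufficiently divisible $L$ it follows that
$$[c_L\alpha]=[c_LW\alpha]+\tfrac Lb[\gamma].$$
The first term on the right is torsion by 4.1(b). So $[c_L\alpha]\otimes\frac1L=[\gamma]\otimes\frac1b$, which is independent of $L$.

Compactification respects tensor products and, for sufficiently divisible $L$, triviality. So $w$ is a homomorphism on classes. It vanishes on wraps by 4.1(b). Since $c_L\mathrm{St}_b\gamma=\gamma^{\otimes L/b}$, we have $w\circ\mathrm{St}=\mathrm{id}$. The map $F$ is surjective by 4.1(a), and $F\circ\mathrm{St}=0$. All of this holds for $\mathfrak Q^h$ too.

It remains to show that $\ker F\subseteq\operatorname{im}\mathrm{St}$. For $\mathfrak Q$ this is 4.2. For $\mathfrak Q^h$, suppose that a $P'$-periodic deformation joins the identity to $\alpha\otimes\mathrm{id}$. Wrap with a bound $r$ that is valid for the whole deformation. By 4.1(c), $[W\alpha]=0$ in $\mathfrak Q^h(I,P)$. Then (2) shows that $[\alpha]$ is the class of a stack. ∎

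## 5. Iteration and coarse graining

*Proof of 1.1.* (a) Let $\alpha_0=\alpha$ have range $r$, and put $r_k=6^kr$. For $k=0,\dots,d-1$, let $\alpha_{k+1}$ be the wrap of $\alpha_k$ along axis $k+1$, taken with the bound $r_k$. By 4.1(a), $\alpha_k$ has range $r_k$, is periodic along the first $k$ axes, and has the class of $\alpha$ in $\mathfrak Q(d)$.

So $\alpha_d$ is periodic. Choose a common period $b\ge r_d$ that depends only on $d$ and $r$. Merge each cube of side $b$ into one site. The result is translation invariant of range $1$, and it has the same class by 3.4.

(b) Translation does not change a class, by 2.4. So we may assume that $\alpha$ and $\beta$ agree on $[-R,R]^d$. Put $R_k=R-(6^k-1)r$. Then $R_{k+1}=R_k-5r_k$, and $R_k\ge17r_k$ for $k<d$. We claim that $\alpha_k$ and $\beta_k$, as QCA of range $r_k$, agree on
$$\mathbb Z^k\times[-R_k,R_k]^{d-k}.$$

This holds for $k=0$. Assume it for some $k<d$. By 4.1(d), the wraps act identically wherever the last $d-k-1$ coordinates are at most $R_k-r_k$ in absolute value. Their spin systems coincide wherever those coordinates are at most $R_k+r_k=R_{k+1}+r_{k+1}$. This proves the claim for $k+1$. For $k=d$ it says that $\alpha_d=\beta_d$, whence $[\alpha]=[\beta]$.

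(c) Center the given cube at the origin. The wraps in (a) use only site dimensions that occur in $[-R,R]^d$, since $18r_{d-1}=R$. So the representative found in (a) has a site dimension $m$ bounded in terms of $d$, $r$ and $n$.

Fix $m$, and consider pairs of linear maps $\mathcal A(0)\to\mathcal A(B_1(0))$. Require that each is a unital $*$-homomorphism whose translates have commuting images, and that the two resulting endomorphisms are inverse to each other. These are finitely many real polynomial conditions. A real algebraic set has finitely many path components [3, §§2.4–2.5], and a path in this one is a deformation. This proves finiteness. Taking the union over $r$ and $n$ proves countability. ∎

*Proof of 1.2.* Apply 4.3 to $\mathfrak Q(I,I)$ along the first axis. Then apply it to both summands along the second axis, and continue, using $\mathbb Q\otimes\mathbb Q=\mathbb Q$. At each step an axis is either kept, with its periodicity forgotten, or compactified.

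The summand in which exactly the axes in $J$ are kept is $\mathfrak Q(d)$ if $J=I$, and is $\mathfrak Q(|J|)\otimes\mathbb Q$ otherwise. In the latter case the projection is $w_J$. The summand for $J=\emptyset$ vanishes. The argument for $\mathfrak Q^h$ is identical. ∎

Let $\alpha^{[b]}$ be the **coarse graining** of $\alpha$, in which each cube of side $b$ is merged into one site.

**Corollary 5.1.** *Let $b\ge2$. A periodic QCA $\alpha$ satisfies $[\alpha^{[b]}]=[\alpha]$ in $\mathfrak Q_{\rm per}(d)$ if and only if all its weak invariants vanish. Every class of $\mathfrak Q(d)$ contains such a fixed point, and it is unique up to periodic equivalence.*

This is an infinite lattice counterpart of the coherence results of [4], valid in every dimension.

*Proof.* A circle of length $L$ for $\alpha^{[b]}$ is a circle of length $bL$ for $\alpha$. Merging along the axes that are kept does not change a class, by 3.4. So coarse graining fixes the class in $\mathfrak Q(d)$ and multiplies $w_J$ by $b^{d-|J|}$. Now use 1.2. ∎

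For the remaining consequences we use two known facts.

1. The index is an isomorphism $\mathfrak Q(1)\cong\mathbb Q_{>0}$. Translation of a chain of $n$-dimensional qudits by one step has index $n^{\pm1}$. A QCA of range $\rho$ with site dimensions at most $n$ has $|\log\operatorname{ind}|\le\rho\log n$ [6].
2. $\mathfrak Q(2)=0$ [5, 8].

Together with 1.2 they give Table 1.

By a **shift** we mean a tensor product of QCA, each of which translates a periodic array of qudit chains along one axis.

**Remark 5.2.** Let $d\ge2$ and consider a shift along axis $i$. Compactifying axis $i$ makes it a layer of single-site gates. It is also a stack along every other axis. So it is trivial in $\mathfrak Q(d)$, and its only nonzero weak invariant is $w_{\{i\}}$. Varying the qudit dimensions, the direction and the spacing of the chains realizes all of $\Phi$. Thus the summands with $|J|=1$ in 1.2 are exactly the classes of shifts.

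**Corollary 5.3.** *Let $\alpha$ be periodic, and suppose that $\alpha\otimes\mathrm{id}$ is a circuit whose gates and ancillas need not be periodic.*

*(a) If $d\le3$, or if $[\alpha]$ has finite order in $\mathfrak Q_{\rm per}(d)$ modulo shifts, then $\alpha$ is equivalent to a shift by a periodic circuit with periodic ancillas.*

*(b) If in addition the given ancillas have bounded dimension, then $\alpha$ is trivial in $\mathfrak Q_{\rm per}(d)$.*

By [7], the finite order hypothesis holds for all translation invariant Clifford QCA over prime qudits. The circuits here need not be Clifford.

*Proof.* For $d=1$, both claims are contained in 1.2. Let $d\ge2$.

(a) The class in $\mathfrak Q(d)$ vanishes by assumption. The invariants with $2\le|J|<d$ vanish as well. For $d\le3$ this is because $\mathfrak Q(2)=0$. In the other case they are torsion elements of rational vector spaces. Apply 1.2 and 5.2.

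(b) We must show that $w_{\{i\}}(\alpha)=0$. Let $\rho$ bound the light cone of the circuit, and let $n$ bound the site dimensions, ancillas included. Compactify all axes $j\ne i$ with lengths $L_j$, and call the result $c\alpha$. Put $V=\prod_{j\ne i}L_j$.

Identify the compactified lattice with $B=\mathbb Z\times\prod_{j\ne i}[0,L_j)$, and place on it the ancillas that lie in $B$. Let $C_B$ consist of the gates contained in $B$. Then $C_B^{-1}(c\alpha\otimes\mathrm{id})$ has range $2\rho$ and the same index as $c\alpha$. It is the identity except on at most $2\rho V\sum_jL_j^{-1}$ of the lines parallel to axis $i$. Restricting it to these lines gives
$$\frac{|\log\operatorname{ind}c\alpha|}{V}\le4\rho^2\log n\sum_{j\ne i}\frac1{L_j}.$$
The left side equals $|\log w_{\{i\}}(\alpha)|$, and the $L_j$ can be taken arbitrarily large. The map $\log:\Phi\to\mathbb R$ is injective, because the logarithms of primes are linearly independent over $\mathbb Q$. Hence $w_{\{i\}}(\alpha)=0$. ∎

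## 6. Invertible states

For a QCA $\alpha$ and a state $\psi$, write $\alpha\psi=\psi\circ\alpha^{-1}$. Two states are **in the same phase** if they are related by a circuit after each is tensored with a pure product state. Invertibility is a property of the phase.

Choose a unit vector at each site. Let $p_s$ be the projector onto it, and let $\omega$ be the product state. Tensor products of spin systems get the tensor products of these vectors. Call a QCA **pointed** if $\alpha\omega=\omega$. Call a gate $u$ pointed if $|\omega(u)|=1$, and a circuit pointed if all its gates are.

**Remark 6.1.** A QCA is pointed exactly when $\omega(\alpha(p_s))=1$ for every $s$. This is a condition on single sites, so splices and wraps of pointed QCA are pointed. The gates used to prove 2.2–2.4, 3.2, 3.3 and 4.1(a) for $\mathfrak Q$ are swaps and images of pointed gates under pointed QCA. These are pointed. Hence those statements hold for pointed QCA and pointed circuits, with the same proofs.

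Add an axis $t$ to $\mathbb Z^d$, and let $G$ be a pointed QCA on $\mathbb Z^{d+1}$. A **truncation** of $G$ is a QCA $\theta$ on the same system that is the identity for $t\ll0$ and equals $G$ for $t\gg0$. Then $(\theta\omega)(p_s)=1$ outside a slab. So $\theta\omega$ is a pure state on that slab, tensored with $\omega$ elsewhere. Collapsing the slab gives a state $\partial\theta$ on $\mathbb Z^d$. Thickening the slab only tensors $\partial\theta$ with a product state.

We encode a state in such a QCA by Kitaev's pump [14].

*Proof of 1.3.* Let $\psi\otimes\psi'=C\omega$, where $\psi$ and $\psi'$ live on spin systems $q$ and $q'$, and $C$ is a circuit. After changing $C$ by single-site gates, we may assume that $\omega$ factorizes between $q$ and $q'$.

Place a copy of $q\otimes q'$ at each $t\in\mathbb Z$. Let $C_{t,t'}$ be $C$ acting on the copy of $q$ at $t$ and the copy of $q'$ at $t'$. Put
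$$A=\prod_tC_{t,t},\qquad B=\prod_tC_{t+1,t},\qquad G=B^{-1}A .$$
Both $A\omega$ and $B\omega$ equal $\bigotimes_t(\psi\otimes\psi')$, so $G$ is a pointed QCA. It is also a $t$-periodic circuit, though its gates need not be pointed. Keeping only the factors with $t\ge0$ in $A$ and $B$ gives a truncation $\theta$. The state $\theta\omega$ is $\psi$ on the copy of $q$ at $t=0$ and $\omega$ elsewhere.

Wrap $G$ successively along the $d$ original axes. This gives a periodic pointed QCA $G'$. By 4.3, the wrap of a trivial QCA is trivial, since both $F$ and $w$ vanish on it. So, after adding periodic ancillas, $G'$ is a periodic circuit. Deleting its gates that meet $t<0$ gives a truncation $\theta'$, and $\varphi=\partial\theta'$ is a periodic state on $\mathbb Z^d$.

By 6.1 and 4.1(a), $G$ and $G'$ are equivalent through pointed circuits. Extend both by identities to a common spin system, and extend $\theta$ and $\theta'$ likewise. Then $G=G'E$ for a pointed circuit $E$. Let $E_+$ consist of the gates of $E$ contained in $t\ge0$, and put
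$$\delta=\theta\,(\theta'E_+)^{-1}.$$
This QCA is the identity for large $|t|$, so we may regard it as a QCA on $\mathbb Z^d$. Since $E_+\omega=\omega$, we have $\theta\omega=\delta\,\theta'\omega$. Thus $\psi$ is in the phase of $\delta\chi$, where $\chi$ is $\varphi$ tensored with a product state.

Now $\delta\otimes\mathrm{id}=(\delta\otimes\delta^{-1})(\mathrm{id}\otimes\delta)$, and $\delta\otimes\delta^{-1}$ is a circuit. So $\delta\chi$ is in the phase of $\varphi\otimes\delta\omega$. By 1.1(a), $\delta$ is equivalent to a translation invariant QCA $\delta'$. Hence $\delta\omega$ is in the phase of $\delta'\omega'$, for any translation invariant pure product state $\omega'$ on the system of $\delta'$. Therefore $\psi$ is in the phase of the periodic state $\varphi\otimes\delta'\omega'$. ∎

**Remark 6.2.** We have not shown that $\mathfrak Q(d)\to\mathfrak Q^h(d)$ is injective, so countability is proved only up to deformation. We do not know whether 5.3(b) holds for $d\ge4$ without the finite order hypothesis. Strict locality is used in 3.1, so our results do not cover dynamics or states with decaying tails.
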